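\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eu}{g_{\rm eu}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\RCD}{RCD}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Harmonic maps under lower Ricci bounds]{Failure of $\eps$-regularity for harmonic maps under lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

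\begin{document}

\begin{abstract}
We prove that, in every dimension $n\ge3$, the small energy estimate for smooth harmonic maps is false if the domain is controlled only through lower bounds on Ricci curvature and volume. The target is the round two-sphere, and the domain metrics can be taken uniformly close to any given one. Every finite measure occurs as a defect measure, and strong $W^{1,2}$-limits of smooth harmonic maps can be discontinuous at every point of a non-collapsed Ricci limit space. For $n\ge4$ our limit maps are stationary. We also construct non-constant harmonic maps of finite energy on almost Euclidean metrics of positive Ricci curvature on $\R^n$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The regularity theory of harmonic maps into closed manifolds rests on a small energy estimate, due to Schoen and Uhlenbeck \cite{SU82} for minimizers and to Schoen \cite{Sch84} for arbitrary smooth harmonic maps. On an $n$-dimensional domain it reads
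\begin{equation}\label{eq:epsreg}
r^{2-n}\int_{B_r(x)}|du|^2\le\eps\quad\Longrightarrow\quad r^2\sup_{B_{r/2}(x)}|du|^2\le C.
\end{equation}
It implies that harmonic maps with bounded energy subconverge smoothly away from a closed set of finite $\mathcal H^{n-2}$-measure. Lin \cite{Lin99} proved that the defect measure of such a sequence is $(n-2)$-rectifiable. Evans \cite{Ev91} and Bethuel \cite{Be93} extended \eqref{eq:epsreg} to stationary maps, whose singular set is therefore $\mathcal H^{n-2}$-negligible.

Schoen's proof has two ingredients. The Bochner inequality involves the domain only through a lower Ricci bound. The monotonicity formula \cite{Pr83} is derived under much stronger assumptions. In view of the theory of Ricci limits and of non-collapsed $\RCD$ spaces \cite{CC97,DPG18}, a basic question is whether \eqref{eq:epsreg} holds with constants depending only on $n$, on the target, and on lower bounds for Ricci curvature and volume. Positive results on singular domains are known in the following situations.
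\begin{itemize}
\item Energy minimizing maps are partially regular for bounded measurable metrics \cite{Shi96} and on Alexandrov spaces \cite{Lin97}. On the latter, continuous harmonic maps are locally Lipschitz \cite{GJZ19}.
\item Harmonic maps into ${\rm CAT}(0)$ spaces are locally Lipschitz on Alexandrov spaces \cite{ZZ18} and on $\RCD(K,N)$ spaces \cite{Gi22,MS22}. See \cite{Gen26} for ${\rm CAT}(\kappa)$ targets.
\item Monotonicity and partial regularity for stationary maps persist for a class of piecewise Lipschitz metrics \cite{LW11}.
\end{itemize}
As far as we know, the question was open for general harmonic maps into positively curved targets. We answer it in the negative for every $n\ge3$, with target the round sphere $\Sp^2$.

Let $(M,g)$ be any closed manifold with $\Ric_g>\kappa g$. We find metrics $g_j\to g$ with the same Ricci bound, and smooth harmonic maps $u_j:(M,g_j)\to\Sp^2$ which blow up in every open set and whose energy densities converge to a prescribed finite measure (cf.\ Theorem \ref{th:measure}). The choice of the zero measure disproves \eqref{eq:epsreg}, as well as any uniform monotonicity formula or energy gap. The same construction gives non-constant harmonic maps of finite energy on $\R^n$, for almost Euclidean metrics with $\Ric>0$ (cf.\ Theorem \ref{th:liouville}). Such maps do not exist for the flat metric \cite{GRSB79,Se82}, nor under $\Ric\ge0$ when the target has non-positive curvature \cite{SY76}.

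Our main result is that partial regularity is lost completely in the limit. We can arrange that $g_j$ converges uniformly and that $u_j$ converges \emph{strongly} in $W^{1,2}$ to a map which is discontinuous everywhere, and which is stationary if $n\ge4$ (cf.\ Theorem \ref{th:disc}). The closest earlier result is Rivi\`ere's construction \cite{Ri95} of everywhere discontinuous weakly harmonic maps from the Euclidean $3$-ball to $\Sp^2$. We share with it the plan of inserting cheap singular behaviour at a dense set of points. By Evans' theorem, those maps are neither stationary nor strong limits of smooth harmonic maps on the Euclidean ball.

The proofs combine three observations. First, a lower Ricci bound does not constrain the first derivatives of the metric along a submanifold of codimension two. Thus a neighbourhood of a tiny $(n-2)$-sphere can be made to fibre over a disc with totally geodesic fibres, and every meromorphic function on the disc then defines a harmonic map, which we call a bubble. Deformations which keep the $1$-jet fixed are covered by Gromov's local flexibility lemma, proved in \cite{BH22}. Here the $1$-jet has to change, and we pay for this with a conformal factor depending on the distance from the submanifold. Factors of this kind were used to gain Ricci curvature in \cite{SW15}.

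Second, for maps into a hemisphere the harmonic map equation becomes linear after a conformal change of the domain. Away from the bubbles we only have to solve the Laplace equation.

Third, since the metric is one of the unknowns, the problem is underdetermined. Two nearby solutions can be glued by a compactly supported change of the metric as soon as three fluxes vanish. This is an elementary instance of the method of Corvino \cite{Co00} and Delay \cite{De12}. Bubbles of high degree make the change small in $C^2$, so that the curvature bound survives.

We do not know whether \eqref{eq:epsreg} holds under a lower bound on the sectional curvature, nor whether the map in Theorem \ref{th:disc} can be made stationary when $n=3$.

Section \ref{sec:prel} contains the linear reformulation and the gluing lemma. In Section \ref{sec:rings} we deform the metric near a small sphere and insert a bubble. Section \ref{sec:measure} deals with defect measures and with the example on $\R^n$, and Section \ref{sec:disc} with the everywhere discontinuous limit.

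\section{Preliminaries and notations}\label{sec:prel}

Throughout, $n\ge3$ and manifolds are connected. We write $\B_R\subset\R^n$ for the ball of radius $R$ centred at the origin and $\eu$ for the Euclidean metric, and we identify $\R^2$ with $\CC$. The energy of $u:M\to\Sp^2\subset\R^3$ is $E_g(u)=\int_M|du|_g^2\,d\vol_g$. Norms on a closed manifold refer to a fixed smooth background metric. We shall often use the formula
\begin{equation}\label{eq:conf}
\Ric_{e^{-2\varphi}g}=\Ric_g+(n-2)(\Hess\varphi+d\varphi\otimes d\varphi)+\big(\Delta\varphi-(n-2)|d\varphi|^2\big)g.
\end{equation}

\subsection{Harmonic maps into the sphere}

Fix a smooth positive measure $\mm$ and let $\dive$ be the associated divergence. The \emph{conductivity} of a metric $g$ is the symmetric tensor $A_g:=\frac{d\vol_g}{d\mm}\,g^{-1}$. A function $f$ is $g$-harmonic if and only if $\dive(A_g\,df)=0$. Since $n\ge3$, every positive definite $A$ is the conductivity of exactly one metric: in coordinates in which $\mm$ is the Lebesgue measure, $g=(\det A)^{1/(n-2)}A^{-1}$.

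A smooth map $u:(M,g)\to\Sp^2$ is harmonic when $\Delta u$ is parallel to $u$, that is, when the classical conservation laws
\begin{equation}\label{eq:cons}
\dive\big(A_g(u^i\,du^j-u^j\,du^i)\big)=0,\qquad 1\le i<j\le3,
\end{equation}
hold. If $M$ is closed and $g$ is only continuous, a map $u\in W^{1,2}(M,\Sp^2)$ is \emph{weakly harmonic} if \eqref{eq:cons} holds in the sense of distributions. It is \emph{stationary} if in addition $t\mapsto E_g(u\circ\Phi_t^{-1})$ is differentiable at $t=0$ with zero derivative, whenever $\Phi_t$ is the flow of a smooth vector field.

For a metric $h$ and an $\R^2$-valued function $y$ we set
\[
G(y):=\frac{(y,1)}{\sqrt{1+|y|^2}}\in\Sp^2,\qquad h^y:=(1+|y|^2)^{\frac2{n-2}}\,h .
\]

\begin{lemma}\label{lem:linear}
The map $u=G(y)$ is harmonic for $h^y$ if and only if $y$ is $h$-harmonic.
\end{lemma}

\begin{proof}
If $g=h^y$ then $(u^3)^2A_g=A_h$. Hence the three vector fields in \eqref{eq:cons} are, up to sign,
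\begin{equation}\label{eq:currents}
A_h\,dy^1,\qquad A_h\,dy^2,\qquad y^1A_h\,dy^2-y^2A_h\,dy^1 .
\end{equation}
The third one is divergence free whenever the first two are.
\end{proof}

\begin{definition}
Let $y$ be $h$-harmonic near a closed two-sided hypersurface $S$. We say that $y$ is \emph{balanced} on $S$ if the three fields \eqref{eq:currents} have zero flux through $S$.
\end{definition}

This property is preserved if $y$ is multiplied by a complex number, or $h$ by a positive one. It holds whenever $S$ bounds a compact domain over which $h^y$ and $G(y)$ extend to a smooth metric and a smooth harmonic map.

The next fact goes back to Sampson \cite{Sa78}.

\begin{lemma}\label{lem:rank}
Let $u:M\to\Sp^2$ be a smooth harmonic map whose image is not contained in a great circle. Then $du$ has rank two on a dense set.
\end{lemma}

\begin{proof}
Otherwise, on some open set either $u$ is constant or $u=c\circ f$, with $c$ a unit speed curve and $df\neq0$. In the latter case the equation forces $c$ to be a geodesic. In both cases $e\cdot u$ vanishes on an open set for some unit vector $e$. This function solves $\Delta(e\cdot u)+|du|^2(e\cdot u)=0$, so it vanishes identically by unique continuation \cite{Ar57}.
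\end{proof}

\subsection{A gluing lemma}

\begin{lemma}\label{lem:glue}
Let $S$ be a closed manifold, let $\Omega=S\times[1,2]$ carry a fixed background metric and measure, and let $y_*:\Omega\to\R^2$ be a smooth submersion. There exist $\delta_0,C>0$ with the following property. For $i=1,2$ let $A_i$ be a smooth conductivity and let $y_i$ be a balanced solution of $\dive(A_i\,dy_i)=0$ with $\|y_i-y_*\|_{C^5}\le\delta_0$. Then there are a smooth symmetric tensor $A$ and a smooth solution $y$ of $\dive(A\,dy)=0$ such that $(A,y)=(A_i,y_i)$ near $S\times\{i\}$, $\|y-y_1\|_{C^5}\le C\|y_2-y_1\|_{C^5}$ and
\[
\|A-A_1\|_{C^2}\le C\delta,\qquad\text{where }\ \delta:=\|A_2-A_1\|_{C^5}+\|A_1\|_{C^5}\|y_2-y_1\|_{C^5}.
\]
\end{lemma}

\begin{proof}
We use a standard fact, cf.\ \cite{Mo65}. For every compact set $K$ in the interior of $\Omega$ there is a linear operator $T$, defined on smooth functions supported in $K$ with zero integral, such that $\dive Tf=f$, $\|Tf\|_{C^m}\le C_m\|f\|_{C^m}$, and $Tf$ is supported in a fixed compact subset of the interior. To construct it, one splits $f$ into finitely many pieces with zero integral, each supported in a coordinate cube, and integrates one variable at a time.

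Let $\chi$ be a fixed cut-off function, equal to $0$ near $S\times\{1\}$ and to $1$ near $S\times\{2\}$. Put
\[
\bar A:=A_1+\chi(A_2-A_1),\qquad y:=y_1+\chi(y_2-y_1),\qquad f^\alpha:=-\dive(\bar A\,dy^\alpha).
\]
The functions $f^1,f^2$ are supported in a fixed compact subset of the interior and $\|f^\alpha\|_{C^3}\le C\delta$. Since both solutions are balanced, the divergence theorem gives
\[
\int f^1=\int f^2=\int(y^1f^2-y^2f^1)=0 .
\]
Let $J^\alpha:=Tf^\alpha$. The function $F:=dy^2(J^1)-dy^1(J^2)$ has zero integral, by the last identity and an integration by parts. We can therefore set $Z:=TF$, with the operator $T$ of a larger compact set.

If $\delta_0$ is small, there are vector fields $e_1,e_2$, bounded in $C^4$, with $dy^\alpha(e_\beta)=\delta^\alpha_\beta$. For a bivector field $\Xi$ the vector field $\dive\Xi$ is divergence free, and $d\phi(\dive\Xi)=\dive(\Xi\,d\phi)$ for every function $\phi$. Here $(P\wedge Q)\,d\phi=d\phi(Q)P-d\phi(P)Q$. The bivector fields
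\[
\Xi^1:=Z\wedge e_2,\qquad \Xi^2:=dy^2(Z)\,e_1\wedge e_2
\]
satisfy $\Xi^1dy^2-\Xi^2dy^1=Z$. Hence the fields $I^\alpha:=J^\alpha-\dive\Xi^\alpha$ satisfy $\dive I^\alpha=f^\alpha$, and the matrix $b^{\alpha\beta}:=dy^\beta(I^\alpha)$ is symmetric, because $b^{12}-b^{21}=F-\dive Z=0$. The tensor
\[
B:=\sum_\alpha(I^\alpha\otimes e_\alpha+e_\alpha\otimes I^\alpha)-\sum_{\alpha,\beta}b^{\alpha\beta}e_\alpha\otimes e_\beta
\]
is symmetric and compactly supported in the interior, $B\,dy^\alpha=I^\alpha$ and $\|B\|_{C^2}\le C\delta$. We take $A:=\bar A+B$.
\end{proof}

\section{Bubbles along small spheres of codimension two}\label{sec:rings}

We call a smooth metric $k$ on $\overline\B_4$ \emph{admissible} if $\|k-\eu\|_{C^{20}}\le\eps_0$, where $\eps_0=\eps_0(n)$ is small. Let
\[
\Sigma:=\{x\in\R^n:\ |x|=1,\ x_n=0\},\qquad \rho:={\rm dist}_k(\cdot,\Sigma).
\]
We project the fields $x$ and $e_n$ on the $k$-normal bundle of $\Sigma$ and orthonormalize them. The normal exponential map then gives coordinates $(\theta,z)\in\Sigma\times\{z\in\CC:|z|<1/2\}$ on the tube $\{\rho<1/2\}\subset\B_2$, in which $\rho=|z|$.

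Let $g_D:=(1+|z|^2/2)^{-2}|dz|^2$, which has Gauss curvature $2$. On the tube we define the \emph{model metric}
\[
k_*:=k|_{T\Sigma}+g_D\quad\text{if }n\ge4,\qquad k_*:=(d\ell+\omega)^2+g_D\quad\text{if }n=3 .
\]
In the second formula $d\ell$ is the arclength form of the circle $\Sigma$, and $\omega$ is a fixed $1$-form on the $z$-plane with $\omega(0)=0$ and $d\omega=\sqrt2\,\vol_{g_D}$. This is the local form of the Hopf fibration of the $3$-sphere of curvature $1/2$. In both cases:
\begin{itemize}
\item $k_*=k$ at the points of $\Sigma$, and $\Ric_{k_*}\ge\frac12k_*\ge\Ric_k$;
\item $z$ is a Riemannian submersion from $k_*$ to $g_D$ with totally geodesic fibres of volume $\vol_k(\Sigma)$.
\end{itemize}
In particular, harmonic functions and harmonic maps of the variable $z$ are $k_*$-harmonic.

This section has two results. The first inserts the model metric at almost no cost in Ricci curvature. The second replaces a pole of a harmonic function with a bubble.

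\begin{proposition}\label{prop:ring}
There are $C,t_0>0$, depending only on $n$, such that for every admissible $k$ and every $0<t<t_0$ there is a smooth metric $k_t$ on $\overline\B_4$ satisfying:
\begin{itemize}
\item[(i)] $k_t=k_*$ on $\{\rho\le t\}$ and $k_t=k$ outside $\B_2$;
\item[(ii)] $\|k_t-k\|_{C^0}\le Ct^{1/n}$, $\|k_t\|_{C^1}\le C$ and $\|k_t\|_{C^2}\le C/t$;
\item[(iii)] $\Ric_{k_t}\ge\Ric_k-Ct^{1/n}k$.
\end{itemize}
\end{proposition}

Let $\Pi(q):=(2q,1-|q|^2)/(1+|q|^2)$ be the inverse stereographic projection $\CC\cup\{\infty\}\to\Sp^2$.

\begin{proposition}\label{prop:cap}
For every integer $d\ge1$ there are $\delta_1,C>0$, depending only on $n$ and $d$, with the following property. Let $k$ be admissible, $0<s<1/10$ and $a\in\CC\setminus\{0\}$. Let $w:\{\rho<3s\}\to\CC$ be $k_*$-harmonic. Assume that $y:=a(s/z)^d+w$ is balanced on $\{\rho=2s\}$ and that
\[
\delta:=s^{-9}\big(|a|^{-1}\sup|w|+|a|^2\big)\le\delta_1 .
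\]
Then there are a smooth metric $g$ and a smooth $g$-harmonic map $u:\{\rho<3s\}\to\Sp^2$ such that:
\begin{itemize}
\item[(i)] $(g,u)=(k_*^y,G(y))$ on $\{\rho\ge2s\}$;
\item[(ii)] $(g,u)=(k_*,\Pi(q))$ on $\{\rho\le s\}$, where $q:=\frac a2(s/z)^d$;
\item[(iii)] $\|g-k_*\|_{C^2}\le C\delta$ and $|du|\le C|a|/s$ on $\{s\le\rho\le2s\}$.
\end{itemize}
\end{proposition}

\begin{remark}\label{rem:bubble}
The conformal map $z\mapsto\Pi(q)$ sends $\{|z|\le s\}$ onto $\Pi(\{|q|\ge|a|/2\})$ with multiplicity $d$. Hence $u(\{\rho\le s\})$ omits only a cap of radius $O(|a|)$. The energy of $u$ in $\{\rho\le s\}$ is at most $8\pi d\vol_k(\Sigma)$, and tends to this value as $a\to0$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:ring}]
Let $\eta$ be a cut-off function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and put $\bar k:=k+\eta(\rho/t)(k_*-k)$. Since $k_*-k$ vanishes along $\Sigma$, we have $|\bar k-k|\le C\min\{\rho,t\}$, $\|\bar k\|_{C^1}\le C$ and $\|\bar k\|_{C^2}\le C/t$. Therefore
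\begin{equation}\label{eq:loss}
\Ric_{\bar k}\ge\Ric_k-\frac{C_0}{t}\,\mathbf 1_{\{2t\le\rho\le3t\}}\,\bar k .
\end{equation}
To compensate, let $\xi$ be smooth and non-decreasing, with $\xi=0$ on $[0,1]$ and $\xi=1$ on $[2,\infty)$. Define $\varphi=\varphi(\rho)$ by
\[
\varphi(0)=0,\qquad\varphi'(\rho)=\Lambda\,(t/\rho)^{1/n}\,\xi(\rho/t),\qquad\Lambda:=18nC_0 .
\]
Then $\varphi'\ge0$ and $\varphi''\ge-\varphi'/(n\rho)$. Let $\vartheta:=\rho\,d(\arg z)$. The Christoffel symbols of $\bar k$ in the coordinates $(\theta,z)$ are bounded, so
\[
\Hess_{\bar k}\varphi\ge\frac{\varphi'}{\rho}\Big(\vartheta\otimes\vartheta-\frac1n\,d\rho\otimes d\rho\Big)-C\varphi'\,\bar k .
\]
Both $\vartheta$ and $d\rho$ have $\bar k$-norm $1+O(\rho)$. As $(1-\frac1n)-\frac{n-2}n=\frac1n$, formula \eqref{eq:conf} yields
\[
\Ric_{e^{-2\varphi}\bar k}-\Ric_{\bar k}\ge\frac{\varphi'}{\rho}\Big(\frac1n-C\rho-C\rho\varphi'\Big)\bar k\ge\frac{\varphi'}{2n\rho}\,\bar k\qquad\text{on }\{\rho\le\rho_0\}.
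\]
The last inequality holds for small $\rho_0=\rho_0(n)$ and $t_0$, since $\rho\varphi'\le\Lambda t^{1/n}$. On $\{2t\le\rho\le3t\}$ we have $\varphi'/\rho\ge\Lambda/(9t)$. By \eqref{eq:loss}, it follows that $\Ric_{e^{-2\varphi}\bar k}\ge\Ric_k$ on $\{\rho\le\rho_0\}$.

Finally we set $k_t:=e^{-2\chi\varphi}\bar k$, where $\chi$ is a fixed cut-off function equal to $1$ on $\{\rho\le\rho_0/2\}$ and supported in $\{\rho<\rho_0\}$. On $\{\rho\ge\rho_0/2\}$ we have $\bar k=k$ and $\|\chi\varphi\|_{C^2}\le Ct^{1/n}$, which gives (iii). Property (i) is clear. Property (ii) follows from $|\varphi|\le Ct^{1/n}$, $\varphi'\le\Lambda$ and $|\varphi''|+\varphi'/\rho\le C/t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cap}]
In the variable $\zeta=z/s$ the region $\{s\le\rho\le2s\}$ becomes the fixed collar $\Omega=\Sigma\times\{1\le|\zeta|\le2\}$, which we endow with the standard product measure. When we pass from $(\theta,z)$ to $(\theta,\zeta)$, and change the product measure accordingly, the $\theta\theta$, mixed and normal components of a conductivity are multiplied by $s^2$, $s$ and $1$ respectively. Thus the conductivity $A_*$ of $k_*$ is bounded in $C^5(\Omega)$, uniformly in $s$.

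On $\Omega$ we have $\Pi(q)=G(y_{\rm in})$, with $y_{\rm in}:=2q/(1-|q|^2)$. The map $\Pi(q)$ is smooth and $k_*$-harmonic on the whole tube. By Lemma \ref{lem:linear}, $y_{\rm in}$ is a balanced solution for $A_1:=(1+|y_{\rm in}|^2)^{-1}A_*$. Moreover
\[
\|A_1-A_*\|_{C^5(\Omega)}+\|a^{-1}y_{\rm in}-\zeta^{-d}\|_{C^5(\Omega)}\le C|a|^2,\qquad
\|a^{-1}y-\zeta^{-d}\|_{C^5(\Omega)}\le Cs^{-5}|a|^{-1}\sup|w|,
\]
where the second bound comes from interior estimates for $w$ on balls of radius $s/2$. Both right-hand sides are at most $Cs^4\delta$.

We apply Lemma \ref{lem:glue} to $(A_1,a^{-1}y_{\rm in})$ and $(A_*,a^{-1}y)$, with $y_*=\zeta^{-d}$, and obtain a pair $(A,\tilde y)$. The tensor $(1+|a\tilde y|^2)A$ differs from $A_*$ by at most $Cs^4\delta$ in $C^2(\Omega)$. Going back to $(\theta,z)$ costs at most a factor $s^{-2}$ for the components and $s^{-2}$ for two derivatives. Hence, if $\delta_1$ is small, this tensor is the conductivity of a metric $g$ with $\|g-k_*\|_{C^2}\le C\delta$. The map $u:=G(a\tilde y)$ is $g$-harmonic by Lemma \ref{lem:linear}, and $|du|\le C|a|/s$. Near the two ends of $\Omega$, the pair $(g,u)$ coincides with the pairs in (i) and (ii).
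\end{proof}

\section{Arbitrary defect measures and failure of the Liouville theorem}\label{sec:measure}

In this section we attach bubbles to a constant map.

\begin{theorem}\label{th:measure}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$ with $\Ric_g>\kappa g$ for some $\kappa\in\R$. Let $\mu\ge0$ be a finite Borel measure on $M$. Then there are smooth metrics $g_j$ and smooth harmonic maps $u_j:(M,g_j)\to\Sp^2$ such that:
\begin{itemize}
\item[(i)] $\Ric_{g_j}>\kappa g_j$ and $g_j\to g$ uniformly;
\item[(ii)] $u_j$ converges to a constant in $L^2$, and $|du_j|_{g_j}^2\vol_{g_j}\to\mu$ in duality with $C(M)$;
\item[(iii)] $u_j(U)\to\Sp^2$ in the Hausdorff distance, for every non-empty open set $U\subset M$.
\end{itemize}
\end{theorem}

For instance, there are metrics $g$ on $\Sp^n$ with $\Ric_g>(n-1)g$, arbitrarily $C^0$-close to the round one, which carry non-constant harmonic maps to $\Sp^2$ of arbitrarily small energy.

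\begin{theorem}\label{th:liouville}
For every $n\ge3$ and $\eps\in(0,1)$ there is a smooth metric $g$ on $\R^n$, with $\Ric_g>0$ and $(1-\eps)\eu\le g\le(1+\eps)\eu$, which admits a non-constant smooth harmonic map to $\Sp^2$ of finite energy.
\end{theorem}

In both proofs we construct a harmonic function with poles along small spheres, multiply it by a small constant, and cap the poles by Proposition \ref{prop:cap}. When there are several poles, their phases have to be chosen so that each of them is balanced.

\begin{proof}[Proof of Theorem \ref{th:measure}]
Fix $j$. Choose a $1/j$-dense set of distinct points $x_1,\dots,x_L$ and weights $\mu_l>0$ such that $\sum_l\mu_l\delta_{x_l}$ is $1/j$-close to $\mu$ in the bounded Lipschitz distance.

\textbf{Step 1.} For small $r>0$ the balls $B_{4r}(x_l)$ are disjoint, and on each of them $r^{-2}g$ is admissible in rescaled normal coordinates. Let $\Sigma_l$, $z_l$ and $\rho_l$ be the corresponding spheres and functions, and let $V_l:=\vol_g(\Sigma_l)=O(r^{n-2})$. We fix $r<1/j$ so small that $\sum_lV_l<1/j$ and
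\[
d_l:=\lfloor\mu_l/(8\pi V_l)\rfloor\ge10\qquad\text{for every }l .
\]
We apply Proposition \ref{prop:ring} in each ball with $t$ small, and scale back. This gives a metric $h$ on $M$ with $\Ric_h>\kappa h$ and $\|h-g\|_{C^0}<1/j$, which is a multiple of the model metric on each tube $\{\rho_l\le t\}$.

\textbf{Step 2.} Let $\beta_l$ be a cut-off function of $\rho_l$, equal to $1$ near $\Sigma_l$ and supported in $\{\rho_l<t\}$. The function $\Delta_h(\beta_lz_l^{-d_l})$ vanishes near $\Sigma_l$. It has zero integral, as one sees by integrating in $\arg z_l$. Solving the Poisson equation on $M$, we find an $h$-harmonic function $v_l:M\setminus\Sigma_l\to\CC$ such that $v_l-z_l^{-d_l}$ extends harmonically to $\{\rho_l<t\}$.

We claim that there are phases $\vartheta_l\in\R$ such that $v:=\sum_le^{i\vartheta_l}v_l$ is balanced on each $S_l:=\{\rho_l=t/2\}$. The first two fluxes always vanish, because this is true for $z_l^{-d_l}$ and for functions which are harmonic in the tube. For the third one, set
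\[
W_l(f,f'):=\int_{S_l}\big(\bar f\,\partial_\nu f'-f'\,\partial_\nu\bar f\big),
\]
where $\nu$ points out of the tube. The flux in question is $W_l(v,v)/2i$. We have $W_l(f',f)=-\overline{W_l(f,f')}$. By Green's formula, $W_l(v_m,v_{m'})=0$ if $m,m'\neq l$, and $\sum_lW_l(v_m,v_{m'})=0$ for all $m,m'$. It follows that $W_l(v_l,v_l)=0$ and that the matrix $c_{lm}:=W_l(v_l,v_m)$ is Hermitian. Hence $H(\vartheta):=\sum_{l,m}e^{i(\vartheta_m-\vartheta_l)}c_{lm}$ is real, and
\[
W_l(v,v)=2i\,{\rm Im}\sum_me^{i(\vartheta_m-\vartheta_l)}c_{lm}=i\,\frac{\partial H}{\partial\vartheta_l}.
\]
The claim follows by choosing a maximum point of $H$.

\textbf{Step 3.} Let $y:=\lambda v$ with $\lambda>0$, and let $s<t/3$. Near $\Sigma_l$ the function $y$ has the form required by Proposition \ref{prop:cap}, with $|a|=\lambda s^{-d_l}$ and $\sup|w|\le C\lambda$. Therefore
\[
\delta\le C\big(s^{d_l-9}+\lambda^2s^{-2d_l-9}\big),
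\]
which is as small as we wish if we choose first $s$ and then $\lambda$ small. We define $(g_j,u_j)$ by Proposition \ref{prop:cap}, after scaling back, on the tubes $\{\rho_l<3s\}$, and as $(h^y,G(y))$ elsewhere. Then $u_j$ is smooth and $g_j$-harmonic. The metric $g_j$ can be made arbitrarily $C^2$-close to $h$, so (i) holds.

As $\lambda\to0$ with $s$ fixed, $u_j$ tends to $G(0)$ in $C^1$ outside the tubes $\{\rho_l<s\}$, whose volume is small with $s$. By Remark \ref{rem:bubble}, the image of the $l$-th tube becomes dense in $\Sp^2$. Its energy tends to $8\pi d_lV_l$, which differs from $\mu_l$ by at most $8\pi V_l$. Since this tube lies in $B_{2r}(x_l)$, we obtain (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:liouville}]
Let $\sigma:=\eps/4$ and, in polar coordinates, let
\[
g_0:=dr^2+f(r)^2g_{\Sp^{n-1}},\qquad f(r):=(1-\sigma)r+\sigma\operatorname{arsinh}r .
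\]
This is a smooth metric with $(1-\sigma)^2\eu\le g_0\le\eu$. Since $0<f'\le1$ and $-f''/f\ge\sigma(1+r^2)^{-3/2}$, we have $\Ric_{g_0}\ge\sigma(1+r^2)^{-3/2}g_0$. As in Step 1 above, we modify $g_0$ near one small sphere $\Sigma$. The resulting metric $h$ is as $C^0$-close to $g_0$ as we wish, and $\Ric_h\ge c(1+|x|)^{-3}h$ for some $c>0$.

The Green function of $h$ is bounded by $C|x-x'|^{2-n}$, see \cite{LSW63}. Using it as in Step 2, we find an $h$-harmonic function $v$ on $\R^n\setminus\Sigma$ such that $v-z^{-10}$ extends harmonically across $\Sigma$ and $|v|\le C|x|^{2-n}$ at infinity. The rescalings of $h$ on large annuli are uniformly smooth, so $|D^mv|\le C|x|^{2-n-m}$ at infinity for $m\le2$. In particular the flux of $v^1\nabla v^2-v^2\nabla v^1$ through $\partial\B_R$ tends to zero as $R\to\infty$. Hence $v$ is balanced on the boundaries of small tubes around $\Sigma$.

We now repeat Step 3. Outside a fixed compact set, the factor $(1+\lambda^2|v|^2)^{2/(n-2)}$ changes the Ricci tensor by at most $C\lambda^2|x|^{2-2n}\le C\lambda^2|x|^{-4}$. So the Ricci curvature stays positive for small $\lambda$. The resulting map contains a bubble, and its energy is finite because $|du|^2\le C|x|^{2-2n}$ at infinity.
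\end{proof}

\section{Everywhere discontinuous limits}\label{sec:disc}

We come to the main result of the paper.

\begin{theorem}\label{th:disc}
Let $(M,g_0)$ be a closed Riemannian manifold of dimension $n\ge3$ with $\Ric_{g_0}>\kappa g_0$. Let $u_0:(M,g_0)\to\Sp^2$ be a smooth harmonic map whose image is not contained in a great circle, and let $\eps>0$. Then there are smooth metrics $g_j$ with $\Ric_{g_j}>\kappa g_j$ and smooth harmonic maps $u_j:(M,g_j)\to\Sp^2$ such that:
\begin{itemize}
\item[(i)] $g_j$ converges uniformly to a continuous Riemannian metric $g_\infty$ with $\|g_\infty-g_0\|_{C^0}<\eps$;
\item[(ii)] $u_j$ converges strongly in $W^{1,2}$ to a map $u_\infty$ with $\|u_\infty-u_0\|_{W^{1,2}}<\eps$;
\item[(iii)] $U\cap u_\infty^{-1}(O)$ has positive measure for all non-empty open sets $U\subset M$ and $O\subset\Sp^2$, so every representative of $u_\infty$ is discontinuous at every point;
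\item[(iv)] $u_\infty$ is weakly harmonic for $g_\infty$, and it is stationary if $n\ge4$.
\end{itemize}
\end{theorem}

\begin{remark}
By Theorem \ref{th:measure}, suitable initial data of arbitrarily small energy exist arbitrarily close to any metric with $\Ric>\kappa$. The space $(M,g_\infty)$ is a non-collapsed Ricci limit, hence a non-collapsed $\RCD(\kappa,n)$ space, and all its tangent cones are Euclidean.
\end{remark}

The theorem follows by iterating a local statement: a bubble can be added, at arbitrarily small cost, near any point where the map has rank two.

\begin{proposition}\label{prop:plant}
Let $(M,g)$ be closed with $\Ric_g>\kappa g$, let $u:(M,g)\to\Sp^2$ be smooth and harmonic, and assume that $du_p$ has rank two. For every $\eps>0$ there are a smooth metric $g'$ and a smooth $g'$-harmonic map $u':M\to\Sp^2$ such that:
\begin{itemize}
\item[(i)] $(g',u')=(g,u)$ outside $B_\eps(p)$, and $\Ric_{g'}>\kappa g'$;
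\item[(ii)] $\|g'-g\|_{C^0}<\eps$ and $\|u'-u\|_{W^{1,2}}<\eps$;
\item[(iii)] $u'(B_\eps(p))$ meets every ball of radius $\eps$ in $\Sp^2$;
\item[(iv)] if $n\ge4$, then $\int_M\big(|\nabla(g'-g)|\circ\Phi\big)\,|du'|^2<\eps$ for every $2$-bi-Lipschitz diffeomorphism $\Phi$ of $M$.
\end{itemize}
Here balls, norms and $\nabla$ refer to the background metric.
\end{proposition}

We first deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{th:disc}]
We may assume that $\eps<1$ and that all the tensors $\eps$-close to $g_0$ are uniformly positive definite. Let $(U_j,O_j)_{j\ge1}$ enumerate the pairs of non-empty sets taken from countable bases of $M$ and $\Sp^2$.

Given $(g_{j-1},u_{j-1})$, Lemma \ref{lem:rank} provides a point $p_j\in U_j$ at which $du_{j-1}$ has rank two. We obtain $(g_j,u_j)$ from Proposition \ref{prop:plant}, with a parameter $\eps_j$ so small that $B_{\eps_j}(p_j)\subset U_j$, that $O_j$ contains a ball of radius $\eps_j$, and that
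\begin{equation}\label{eq:choice}
(1+\|g_{j-1}\|_{C^1})\,\eps_j<2^{-j}\eps,\qquad\vol\big(B_{\eps_j}(p_j)\big)\le2^{-j}\vol(N_l)\quad\text{for }1\le l<j .
\end{equation}
Here $N_l:=U_l\cap u_l^{-1}(O_l)$, which is open, and non-empty by Proposition \ref{prop:plant}(iii). By the same property the image of $u_j$ is not contained in a great circle, so the induction continues.

Statements (i) and (ii) follow from \eqref{eq:choice}. The steps after the $l$-th one leave at least half of $N_l$ untouched, which gives (iii). The identities \eqref{eq:cons} pass to the limit, so $u_\infty$ is weakly harmonic.

Let now $n\ge4$, and let $\Phi_t$ be the flow of a smooth vector field $X$. We restrict $t$ to an interval around $0$ on which $\Phi_t$ is $2$-bi-Lipschitz. For $0\le j\le\infty$ set
\[
E_j(t):=E_{g_j}(u_j\circ\Phi_t^{-1})=\int_MA_{\Phi_t^*g_j}(du_j,du_j)\,d\mm .
\]
Then $E_j\to E_\infty$ pointwise, and $E_j'(0)=0$ for finite $j$. The tensor $\partial_tA_{\Phi_t^*g}(x)$ depends linearly on the values of $A_g$ and $\nabla A_g$ at $\Phi_t(x)$, with coefficients bounded in terms of $X$. Since the energies of the $u_j$ are bounded,
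\[
|E_j'(t)-E_{j-1}'(t)|\le C\int_M\big(|\nabla(g_j-g_{j-1})|\circ\Phi_t\big)|du_j|^2+C(1+\|g_{j-1}\|_{C^1})\,\eps_j\le C2^{-j},
\]
with $C$ independent of $j$ and $t$. Thus $E_j'$ converges uniformly, $E_\infty$ is of class $C^1$, and $E_\infty'(0)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plant}}

We shall place a bubble along a sphere of radius $r\to0$ around $p$. At that scale the oscillation of $u$ is of order $r$. Proposition \ref{prop:cap} requires it to be much smaller than a power of the width of the model tube. By Proposition \ref{prop:ring}, this width is a power of the Ricci curvature that we can afford to lose at scale $r$, which is only of order $r^2$. So we first raise the latter to $r^\gamma$, by a deformation which is small in $C^{0,\gamma}$. We take
\[
d:=50n,\qquad\gamma:=1/d .
\]

After a rotation of $\Sp^2$, we can choose coordinates $x\in\overline\B_R$ centred at $p$, with $R<1/2$ and with domain inside $B_\eps(p)$, such that $g(0)=\eu$ and $u=G(y)$, where $y$ is a submersion with $y(0)=0$. Define $h$ by $h^y=g$. Then $h(0)=\eu$ and $y$ is $h$-harmonic. We shall fix $R$, then a small $\sigma>0$, and finally $r<R/16$.

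\medskip
\textbf{Step 1.} We increase the Ricci curvature near $p$. In this step the constants do not depend on $\sigma$ and $r$. Let $\varrho:=(|x|^2+r^2)^{1/2}$ and $\psi:=\sigma\chi\varrho^\gamma$, where $\chi$ is a cut-off function equal to $1$ on $\B_{R/4}$ and supported in $\B_{R/2}$. In the Euclidean metric,
\[
(\Delta\varrho^\gamma)\,\eu+(n-2)D^2\varrho^\gamma\ge\gamma\varrho^{\gamma-2}(n-1)\Big(2-(2-\gamma)\frac{|x|^2}{\varrho^2}\Big)\eu\ge2\gamma^2\varrho^{\gamma-2}\eu .
\]
Computing with $\tilde g\in\{g,h\}$ instead produces an error $O(\varrho^{\gamma-1})$, which is absorbed if $R$ is small. Suppose that $\|\psi'\|_{C^2}\le C\sigma$. The terms of \eqref{eq:conf} which are quadratic in $\psi+\psi'$ are $O(\sigma^2\varrho^{2\gamma-2})$, so for small $\sigma$ we get
\begin{equation}\label{eq:gain}
\Ric_{e^{-2(\psi+\psi')}\tilde g}\ge\Ric_{\tilde g}+\big(\sigma\gamma^2\varrho^{\gamma-2}\,\mathbf 1_{\B_{R/4}}-C\sigma\big)\eu .
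\end{equation}

Let $h_1:=e^{-2\psi}h$, and let $y_1$ be the $h_1$-harmonic function on $\B_R$ which equals $y$ on the boundary. Since $\|\psi\|_{C^{0,\gamma}}\le C\sigma$, the Schauder estimates in divergence form \cite[Theorems 8.16 and 8.33]{GT01} show that $e:=y_1-y$ satisfies $\|e\|_{C^{1,\gamma}}\le C\sigma$. We subtract a constant from $y_1$, so that $e(0)=0$. We have
\[
\Delta_he=(n-2)\langle d\psi,dy_1\rangle_h .
\]
On the ball of radius $\varrho(x)/8$ around a point $x\in\B_{3R/4}$, we have $|e|\le C\sigma\varrho$, and the scale invariant $C^{0,\gamma}$-norm of the right-hand side is at most $C\sigma\varrho^{\gamma-1}$. The interior Schauder estimates give $|D^2e|\le C\sigma/\varrho$. Since $|y_1|^2-|y|^2=e\cdot(2y+e)$ and $|2y+e|\le C\varrho$, we deduce that
\begin{equation}\label{eq:square}
\big\||y_1|^2-|y|^2\big\|_{C^2(\B_{3R/4})}\le C\sigma .
\end{equation}

Outside $\B_{R/2}$ the function $e$ is $h$-harmonic, so $\|e\|_{C^5}\le C\sigma$ on the annulus $\{3R/5\le|x|\le7R/10\}$. Both $y_1$ and $y$ are balanced there, as they are harmonic in the whole ball for $h_1$ and $h$ respectively. By Lemmas \ref{lem:glue} and \ref{lem:linear} we obtain a metric $g_1$ and a $g_1$-harmonic map $u_1$ on $M$, equal to $(h_1^{y_1},G(y_1))$ on $\B_{3R/5}$ and to $(g,u)$ outside $\B_{7R/10}$. On the annulus $\|g_1-g\|_{C^2}\le C\sigma$. On $\B_{3R/5}$ we have $g_1=e^{-2(\psi+\psi')}g$ with $\|\psi'\|_{C^2}\le C\sigma$, by \eqref{eq:square}. Therefore, for small $\sigma$,
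\begin{equation}\label{eq:step1}
\Ric_{g_1}>\kappa g_1,\qquad\|g_1-g\|_{C^0}+\|u_1-u\|_{C^1}\le C\sigma,\qquad|\nabla(g_1-g)|\le C\sigma/\varrho .
\end{equation}

\medskip
\textbf{Step 2.} We fix $\sigma$ and insert the bubble in $\B_{3r}$. From now on constants may depend on $\sigma$, but not on $r$. In the variable $X=x/r\in\overline\B_4$ set
\[
k:=r^{-2}h_1,\qquad Y:=r^{-1}y_1,\qquad\tau:=r^\gamma,\qquad t:=\tau^{2n},\qquad s:=\tau^{2n+1},
\]
so that $r=\tau^d$. As $r\to0$ the metric $k$ converges smoothly to $\eu$, so it is eventually admissible. By \eqref{eq:gain}, $\Ric_k\ge c\tau\,\eu$ for some $c>0$. The function $Y$ is $k$-harmonic, $Y(0)=0$, and $DY=Dy_1(0)+O(\tau)$. Along a sequence $r\to0$, to which we restrict, $Y$ converges in $C^5(\overline\B_3)$ to a linear map $y_*$. This map has rank two, because $|Dy_1(0)-Dy(0)|\le C\sigma$ with the constant of Step 1.

Let $k_t$ be given by Proposition \ref{prop:ring}. Then
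\begin{equation}\label{eq:kt}
\|k_t-k\|_{C^0}\le C\tau^2,\qquad\Ric_{k_t}\ge(c\tau-C\tau^2)\,\eu .
\end{equation}
Let $Y_t$ be $k_t$-harmonic on $\B_4$ and equal to $Y$ on $\partial\B_4$. The maximum principle and the energy estimate give $|Y_t|\le C$ and $\|Y_t-Y\|_{W^{1,2}}\le C\tau^2$.

Next, let $\beta$ be a cut-off function equal to $1$ on $[0,1/2]$ and supported in $[0,1)$, and set
\[
v:=\beta(\rho/t)\,(t/z)^d+w_0 .
\]
Here $w_0$ is the smooth function vanishing on $\partial\B_4$ which makes $v$ $k_t$-harmonic off $\Sigma$. Since $|\Delta_{k_t}w_0|\le Ct^{-2}$ and the metrics $k_t$ are uniformly elliptic, we have $|w_0|\le Ct^{-2}$ by \cite[Theorem 8.16]{GT01}. We consider
\[
y_2:=rY_t+\lambda v,\qquad\lambda\in\CC,\quad|\lambda|=\tau^{3d/2},
\]
and we note that $|\lambda w_0|\le Cr\tau^{d/2-4n}\le Cr\tau^2$.

The phase of $\lambda$ can be chosen so that $y_2$ is balanced on $\{\rho=2s\}$. Indeed, the first two fluxes vanish as in the proof of Theorem \ref{th:measure}. The third one is a quadratic form in $y_2$. It vanishes on $rY_t$, which is harmonic across $\Sigma$. It also vanishes on $\lambda v$, since it can be computed on $\partial\B_4$, where $v=0$. What remains is a real linear function of $\lambda\in\CC$, and this has a zero on every circle centred at the origin. With this choice, $y_2$ is also balanced on the spheres $\partial\B_{R'}$ with $2<R'<4$.

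On $\{\rho<3s\}$ we have $y_2=a(s/z)^d+w$, with $|a|=|\lambda|\tau^{-d}=\tau^{d/2}$ and $\sup|w|\le Cr=C\tau^d$. Thus Proposition \ref{prop:cap} applies, with
\[
\delta\le C\tau^{-9(2n+1)}\tau^{d/2}=C\tau^{7n-9}\le C\tau^2 .
\]
We define a metric $k'$ and a harmonic map $u'$ on $\B_3$ in three pieces.
\begin{itemize}
\item On $\{\rho\le2s\}$ we take the pair given by Proposition \ref{prop:cap}. There $\|k'-k_*\|_{C^2}\le C\tau^2$, so $\Ric_{k'}\ge\frac14k'$.

\item On $\B_{5/2}\cap\{\rho\ge2s\}$ we take $(k_t^{y_2},G(y_2))$. We have $|y_2|\le C|a|$ on $\{\rho\ge s\}$. By Proposition \ref{prop:ring}(ii), the interior Schauder estimates hold with uniform constants on balls of radius $s/2$. They give $s|Dy_2|+s^2|D^2y_2|\le C|a|$ in this region. As $|a|/s\le\tau$, the conformal factor is $1+O(\tau^2)$ in $C^2$. Since $k_t$ is bounded in $C^1$, \eqref{eq:conf} and \eqref{eq:kt} yield $\Ric_{k'}\ge(c\tau-C\tau^2)\eu$.

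\item On $\{5/2\le|X|\le3\}$ we have $\|r^{-1}y_2-Y\|_{C^5}\le C\tau^2$, by interior estimates for $k$-harmonic functions on $\B_4\setminus\overline\B_2$. Lemma \ref{lem:glue} joins $(A_k,r^{-1}y_2)$ to $(A_k,Y)$ by a pair $(A,\tilde y)$. We take the metric with conductivity $(1+r^2|\tilde y|^2)A$ and the map $G(r\tilde y)$. Here $\|k'-k\|_{C^2}\le C\tau^2$, so again $\Ric_{k'}\ge(c\tau-C\tau^2)\eu$.
\end{itemize}
The pieces fit together smoothly, and $(r^2k',u')=(g_1,u_1)$ near $\{|X|=3\}$. For small $r$ we have obtained
\begin{equation}\label{eq:step2}
\Ric_{k'}\ge\frac c2\,\tau\,k',\qquad\|k'-\eu\|_{C^0}=o(1),\qquad\|k'\|_{C^1}\le C,\qquad\int_{\B_3}|du'|^2\le C .
\end{equation}
The last bound follows from Remark \ref{rem:bubble}, since $|du'|\le C|a|/s\le C$ on $\{\rho\ge s\}$.

\medskip
\textbf{Step 3.} We go back to the variable $x$. We let $(g',u')$ be $(r^2k',u')$ on $\B_{3r}$ and $(g_1,u_1)$ elsewhere. On $\B_{3r}$ we have $\Ric_{g'}\ge\frac c2r^{\gamma-2}g'>\kappa g'$ for small $r$, so (i) holds. Property (iii) follows from Remark \ref{rem:bubble}, because $a\to0$. By \eqref{eq:step1} and \eqref{eq:step2},
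\[
\|g'-g\|_{C^0}+\|u'-u\|_{W^{1,2}}+\|\nabla(g'-g)\|_{L^1}\le C_1\sigma+o(1)\qquad\text{as }r\to0,
\]
where $C_1$ does not depend on $\sigma$. This gives (ii) if we choose $\sigma$, and then $r$, small enough.

Finally, $|\nabla(g'-g)|\le C/r$ on $M$ and $\int_{\B_{3r}}|du'|^2\le Cr^{n-2}$. Outside $\B_{3r}$, $|du'|$ is bounded independently of $\sigma$ and $r$. Splitting the integral in (iv) accordingly, we bound it by $Cr^{n-3}+C_2\sigma+o(1)$, where $C_2$ does not depend on $\sigma$ and all terms are uniform in $\Phi$. When $n\ge4$ this can be made smaller than $\eps$. \qed

\begin{thebibliography}{99}

\bibitem{Ar57} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem{BH22} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

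\bibitem{Be93} F. Bethuel, \emph{On the singular set of stationary harmonic maps}, Manuscripta Math. \textbf{78} (1993), 417--443.

\bibitem{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem{Co00} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.

\bibitem{De12} E. Delay, \emph{Smooth compactly supported solutions of some underdetermined elliptic PDE, with gluing applications}, Comm. Partial Differential Equations \textbf{37} (2012), 1689--1716.

\bibitem{DPG18} G. De Philippis and N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. \textbf{5} (2018), 613--650.

\bibitem{Ev91} L. C. Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. \textbf{116} (1991), 101--113.

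\bibitem{GRSB79} W.-D. Garber, S. N. M. Ruijsenaars, E. Seiler and D. Burns, \emph{On finite action solutions of the nonlinear $\sigma$-model}, Ann. Physics \textbf{119} (1979), 305--325.

\bibitem{GJZ19} H. Ge, W. Jiang and H.-C. Zhang, \emph{Partial regularity of harmonic maps from Alexandrov spaces}, arXiv:1907.09646.

\bibitem{Gen26} L. Gennaioli, \emph{Lipschitz continuity of harmonic maps between ${\rm RCD}(K,N)$ spaces and ${\rm CAT}(\kappa)$ spaces}, arXiv:2607.27010.

\bibitem{Gi22} N. Gigli, \emph{On the regularity of harmonic maps from ${\rm RCD}(K,N)$ to ${\rm CAT}(0)$ spaces and related results}, arXiv:2204.04317.

\bibitem{GT01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{LW11} H. Li and C. Wang, \emph{Harmonic maps on domains with piecewise Lipschitz continuous metrics}, arXiv:1108.4298.

\bibitem{Lin97} F.-H. Lin, \emph{Analysis on singular spaces}, in Collection of papers on geometry, analysis and mathematical physics, World Scientific, 1997, 114--126.

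\bibitem{Lin99} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. \textbf{149} (1999), 785--829.

\bibitem{LSW63} W. Littman, G. Stampacchia and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963), 43--77.

\bibitem{MS22} A. Mondino and D. Semola, \emph{Lipschitz continuity and Bochner--Eells--Sampson inequality for harmonic maps from ${\rm RCD}(K,N)$ spaces to ${\rm CAT}(0)$ spaces}, arXiv:2202.01590.

\bibitem{Mo65} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{Pr83} P. Price, \emph{A monotonicity formula for Yang--Mills fields}, Manuscripta Math. \textbf{43} (1983), 131--166.

\bibitem{Ri95} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. \textbf{175} (1995), 197--226.

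\bibitem{Sa78} J. H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 211--228.

\bibitem{Sch84} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, in Seminar on nonlinear partial differential equations, MSRI Publ. \textbf{2}, Springer, 1984, 321--358.

\bibitem{SU82} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982), 307--335.

\bibitem{SY76} R. Schoen and S.-T. Yau, \emph{Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature}, Comment. Math. Helv. \textbf{51} (1976), 333--341.

\bibitem{Se82} H. C. J. Sealey, \emph{Some conditions ensuring the vanishing of harmonic differential forms with applications to harmonic maps and Yang--Mills theory}, Math. Proc. Cambridge Philos. Soc. \textbf{91} (1982), 441--452.

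\bibitem{SW15} C. Searle and F. Wilhelm, \emph{How to lift positive Ricci curvature}, Geom. Topol. \textbf{19} (2015), 1409--1475.

\bibitem{Shi96} Y. Shi, \emph{A partial regularity result of harmonic maps from manifolds with bounded measurable Riemannian metrics}, Comm. Anal. Geom. \textbf{4} (1996), 121--128.

\bibitem{ZZ18} H.-C. Zhang and X.-P. Zhu, \emph{Lipschitz continuity of harmonic maps between Alexandrov spaces}, Invent. Math. \textbf{211} (2018), 863--934.

\end{thebibliography}

\end{document}
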